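\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\R{\mathbb{R}}
\newcommand\Pat{\mathcal{P}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Reasonable Bounds for Restricted Progressions of Arbitrary Length in $\F_p^n$: A Random Sampling Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime and $3\le k\le p$. We prove that a subset of $\F_p^n$ with no $k$-term arithmetic progression whose common difference is a non-zero element of $\{0,1\}^n$ has density $O_p((\log\log n)^{-c_k})$. For $k=3$ a bound with three logarithms had been obtained by Bhangale, Khot, Liu and Minzer, while for $k\ge4$ the known bounds came from the density Hales--Jewett theorem. The same estimate holds for every pairwise connected pattern that contains the constant tuples and is the support of a distribution with equal marginals. The proof rests on a finitary form of the random sampling correspondence principle that Jamneshan and Tao used to study the $U^3$ norm.
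\end{abstract}

\section{Introduction}

This paper concerns quantitative forms of Szemer\'edi's theorem in $\F_p^n$ in which the common difference is confined to $\{0,1\}^n$, with an emphasis on bounds that hold for progressions of \emph{every} length.

\subsection{Restricted progressions}

We start with the objects to be counted.

\begin{definition}[Restricted progressions]
Let $p$ be a prime and $3\le k\le p$. A \emph{restricted $k$-term progression} in $\F_p^n$ is a tuple $(x,x+a,\dots,x+(k-1)a)$ with $x\in\F_p^n$ and $a\in\{0,1\}^n\setminus\{0\}$.
\end{definition}

By the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{fk}, a set without such progressions has density $o(1)$ as $n\to\infty$. The problem is to find a \emph{reasonable} rate of decay, meaning one that involves a bounded number of logarithms. The case $k=3$ was highlighted in \cite{green}, \cite{hhm}; see \cite{minzer} for a survey of the surrounding theory. Our first result solves the problem for all $k$.

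\begin{theorem}[Restricted Szemer\'edi theorem]\label{main-ap}
Let $p$ be a prime, $3\le k\le p$ and $n\ge3$. If $A\subset\F_p^n$ contains no restricted $k$-term progression, then
$$\frac{|A|}{p^n}\ll_p(\log\log n)^{-c_k},\qquad c_k\coloneqq\frac1{k2^{k-1}}.$$
\end{theorem}

The closest earlier results are the following.
\begin{itemize}
\item[(i)] For $k=3$, Bhangale, Khot and Minzer \cite{bkm} obtained the bound $O_p((\log\log\log n)^{-c})$ when the difference may lie in $\{0,1,2\}^n$. Bhangale, Khot, Liu and Minzer \cite{bklm6} extended this to $\{0,1\}^n$, and went on to treat combinatorial lines of length three \cite{bklm-lines}. These works rely on inverse theorems for $3$-wise correlations. Theorem \ref{main-ap} removes one logarithm from the bounds of \cite{bkm}, \cite{bklm6}.
\item[(ii)] For $k\ge4$, the only bounds we know of come from proofs of the density Hales--Jewett theorem such as \cite{polymath}, and are of inverse Ackermann type.
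\item[(iii)] Burgin, Fragkos, Kruzel, Lacey and Stokolosa \cite{bfkls} obtained reasonable bounds for certain restricted polynomial progressions, using the inverse theorem of \cite{bklm7} for distributions with no abelian embedding. Arithmetic progressions do have such embeddings.
\item[(iv)] Strong bounds are known in the inverse theorem for the Gowers norms on $\F_p^n$ \cite{milicevic}. However, these norms do not control restricted progressions, even for $k=3$.
\end{itemize}

\subsection{Formulation in terms of patterns}

The additive structure of $\F_p$ plays little role in the proof. The natural setting is the following one.

\begin{definition}[Patterns]
Let $\Sigma$ be a finite set with $|\Sigma|\ge2$, and let $k\ge2$.
\begin{itemize}
\item[(i)] A \emph{pattern} is a set $\Pat\subset\Sigma^k$ that contains all constant tuples. A \emph{$\Pat$-configuration} in $\Sigma^n$ is a tuple of pairwise distinct points $x^1,\dots,x^k$ whose \emph{columns} $(x^1_l,\dots,x^k_l)$, $1\le l\le n$, all lie in $\Pat$.
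\item[(ii)] $\Pat$ is \emph{pairwise connected} if, for all $i\ne j$, the bipartite graph on two copies of $\Sigma$ with edge set $\{(v^i,v^j):v\in\Pat\}$ is connected.
\item[(iii)] $\Pat$ is \emph{balanced} if it is the support of a probability distribution whose $k$ marginals are equal.
\end{itemize}
\end{definition}

\begin{theorem}[Density theorem for patterns]\label{main-pat}
Let $\Pat\subset\Sigma^k$ be a balanced, pairwise connected pattern, and let $n\ge3$. If $A\subset\Sigma^n$ contains no $\Pat$-configuration, then $|A|/|\Sigma|^n\ll_{\Pat}(\log\log n)^{-c_k}$.
\end{theorem}

\begin{example}\label{ex}
The tuples $(x,x+a,\dots,x+(k-1)a)$ with $x\in\F_p$ and $a\in\{0,1\}$ form a pattern. The uniform distribution on it has uniform marginals. The graph for the pair $i,j$ has the edges $(x,x)$ and $(x,x+j-i)$, and is connected since $k\le p$. Thus Theorem \ref{main-pat} implies Theorem \ref{main-ap}.

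Similarly, one can take $k=p^r$ and use the constant tuples together with the tuples $(x+y_t)_{y\in\F_p^r}$, for $x\in\F_p$ and $1\le t\le r$. This gives a bound of the same shape for sets containing no coset of a subspace spanned by $r$ non-zero, disjointly supported vectors in $\{0,1\}^n$.
\end{example}

\begin{remark}
Combinatorial lines of length three or more do not form a pairwise connected pattern, so we obtain nothing new about the density Hales--Jewett theorem itself. We also make no claim that two logarithms are necessary.
\end{remark}

\subsection{Degree lowering via random sampling}

To state the main technical result we need substitutes for the Gowers norms and for affine subspaces. Fix a transitive group $\Gamma$ of permutations of $\Sigma$. For Theorem \ref{main-ap} one can take the translations of $\F_p$.

\begin{definition}[Box averages]
Let $d\ge1$.
\begin{itemize}
\item[(i)] If $\Phi$ is a real function on a product $X=X_1\times\dots\times X_d$ of finite probability spaces, we set
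$$\Box(\Phi)\coloneqq\E_{x^0,x^1\in X}\prod_{\omega\in\{0,1\}^d}\Phi(x_1^{\omega_1},\dots,x_d^{\omega_d}).$$
This is the $2^d$-th power of the usual box norm.
\item[(ii)] Let $\sigma\colon[n]\to\{0,\dots,d\}$ be a \emph{labelling}. Coordinates with label $0$ are called \emph{frozen}. For $x,y\in\Sigma^n$ and $\omega\in\{0,1\}^d$, let $x_\omega$ agree with $y$ at those $l$ with $\sigma(l)\ge1$ and $\omega_{\sigma(l)}=1$, and with $x$ elsewhere. For $f\colon\Sigma^n\to\R$ we set
$$\Box_\sigma(f)\coloneqq\E_{x,y}\prod_{\omega\in\{0,1\}^d}f(x_\omega),$$
and we let $\Box^d(f)$ be the average of $\Box_\sigma(f)$ over all $(d+1)^n$ labellings.
\end{itemize}
\end{definition}

\begin{definition}[Subspaces]\
\begin{itemize}
\item[(i)] An $m$-dimensional \emph{subspace} of $\Sigma^n$ is a map $\iota\colon\Sigma^m\to\Sigma^n$ such that each coordinate of $\iota(y)$ is either constant or of the form $\gamma y_t$ with $\gamma\in\Gamma$ and $t\in[m]$, and every $t$ occurs. If $m=1$ we call it a \emph{line}.
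\item[(ii)] A random subspace $\iota$ is \emph{$\eta$-uniform} if the law of $\iota(y)$, with $y$ drawn uniformly from the domain of $\iota$, is within $\eta$ of uniform in total variation.
\item[(iii)] A \emph{random subcube of density $\beta$} is the $0$-uniform random subspace obtained by leaving each coordinate free independently with probability $\beta$, and fixing the others uniformly at random.
\end{itemize}
\end{definition}

Subspaces are injective, and are closed under composition.

\begin{theorem}[Degree lowering]\label{lower}
Let $d\ge2$. There is $C=C(d,\Sigma)$ such that, whenever $m\ge2$, $n\ge m^C$ and $f\colon\Sigma^n\to[-1,1]$, there is an $O(1/m)$-uniform random $m$-dimensional subspace $\iota$ of $\Sigma^n$ with
$$\E\,\Box^{d-1}(f\circ\iota)\ge\Box^d(f)-O(1/m).$$
\end{theorem}

Because the loss of dimension is only polynomial, Theorem \ref{main-pat} follows from this by a density increment argument in the style of Gowers \cite{gowers}; see Section \ref{conclude-sec}.

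The idea behind Theorem \ref{lower} is taken from the work of Jamneshan and Tao \cite{jt} on the inverse theorem for the $U^3$ norm. Building on Tao and Ziegler \cite{tz}, they show in \cite[Proposition 5.1]{jt} that randomly sampled shifts generate a small model of a large group, namely a separable dynamical system, whose Host--Kra inner products agree with the original Gowers inner products. The structure is then found inside the model. In Section \ref{corr-sec} we likewise replace $d-1$ sides of a box by random samples, now of polynomial size. The additional observation is that the agreement of box averages survives when we pass to lines that \emph{depend on the samples}. Localising to lines can only increase a box average in the mean, while the sampled value is an upper bound for it, so it is trapped. In Section \ref{lower-sec} this allows us to build $\iota$ one line at a time, with only polynomially many conditions on each line. Lines meeting such conditions are supplied by Section \ref{linear-sec}.

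Several other ingredients have precedents. Box averages over random partitions of the coordinates, and density increments obtained by merging coordinates, appear for $k=3$ in \cite{bkm}, \cite{bklm6}. Lemma \ref{plant} is a variant of the changes of measure in \cite{polymath}. The use of sampling to find almost periods goes back to Croot and Sisask \cite{cs}, and our way of turning a permutation symmetry into constancy along an orbit is reminiscent of K\v{r}\'i\v{z} \cite{kriz}. The term ``degree lowering'' is borrowed from \cite{pp}, where the mechanism is different.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$. Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ may depend on $\Sigma$, $k$ and $d$. Finite sets carry the uniform measure. The symbol $\E$ without a subscript averages over all random choices in play. A function is \emph{$1$-bounded} if it takes values in $[-1,1]$.

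Matrices are real and are regarded as integral operators. Thus $(MM')(a,c)=\E_bM(a,b)M'(b,c)$, $\tr M=\E_aM(a,a)$, and $M^*$ is the transpose. In particular, products of $1$-bounded matrices are $1$-bounded. We put $\langle M,M'\rangle=\tr(M^*M')$, and use the Schatten norms $\|M\|_2=\langle M,M\rangle^{1/2}$ and $\|M\|_4=\|M^*M\|_2^{1/2}=\|MM^*\|_2^{1/2}$. Recall that $\|M\|_{\mathrm{op}}\le\|M\|_4\le\|M\|_2$ and $\|MM'\|_2\le\|M\|_4\|M'\|_4$. The facts we need about box averages are collected in Appendix \ref{box-app}.

\section{Finding invariant lines}\label{linear-sec}

\subsection{Planting}

We first show that a word written on a few random coordinates is undetectable, even if it depends on those coordinates.

\begin{lemma}[Planting a word]\label{plant}
Let $\mathcal A$ be a set of size $r$, and let $\phi\colon[L]\to[n]$ be a uniformly random injection.
\begin{itemize}
\item[(i)] Let $w\in\mathcal A^L$ be a random word, arbitrarily correlated with $\phi$. Form $x\in\mathcal A^n$ by setting $x\circ\phi=w$ and filling the other coordinates independently and uniformly. Then the law of $x$ is within $O_r(L/\sqrt n)$ of uniform.
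\item[(ii)] Let $G\colon\mathcal A^n\to[-1,1]$, and let $G_\phi(u)$ be the mean of $G$ on $\{x:x\circ\phi=u\}$. Then
$$\E\max_{u,v\in\mathcal A^L}|G_\phi(u)-G_\phi(v)|\ll_rL/\sqrt n.$$
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $L\le\sqrt n$. In (i), the law of $x$ has density $\psi(x)=\E_{\phi,w}\,r^L1_{x\circ\phi=w}$. If $U,U'$ are the images of two independent copies of $\phi$, then
$$\E_x\psi(x)^2\le\E\,r^{|U\cap U'|}=\E\sum_{T\subset U}(r-1)^{|T|}1_{T\subset U'}\le\Big(1+\frac{(r-1)L}n\Big)^L=1+O_r(L^2/n).$$
Hence $\E_x|\psi(x)-1|\ll_rL/\sqrt n$. For (ii), apply (i) with $w$ a maximiser of $G_\phi$, then with $w$ a minimiser, and subtract.
\end{proof}

\subsection{Functions of low rank}

We say that $g'\colon\Sigma^N\to\R$ has \emph{rank at most $K$ across} a set $I\subset[N]$ if it is a sum of $K$ functions of the form $a(x_I)b(x_{[N]\setminus I})$. For $g\colon\Sigma^N\to[-1,1]$ define
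$$e_K(g)\coloneqq\E_{I\subset[N]}\min_{g'}\E_x|g(x)-g'(x)|^2,$$
where $g'$ ranges over the $1$-bounded functions of rank at most $K$ across $I$.

\begin{proposition}[Invariant lines]\label{lines}
There is $C=C(\Sigma)$ with the following property. Let $F,K\ge1$, $0<\eta\le1/2$ and $N\ge(FK/\eta)^C$. Let $\mathcal G$ be a family of at most $F$ functions $\Sigma^N\to[-1,1]$. Then there is an $\eta$-uniform random line $\ell$ in $\Sigma^N$ such that
$$\E|g(\ell(y))-g(\ell(y'))|^2\ll e_K(g)+\eta$$
for all $g\in\mathcal G$ and $y,y'\in\Sigma$.
\end{proposition}

\begin{proof}
Put $\zeta\coloneqq\eta/K$ and $L\coloneqq\lceil C_0F^2\zeta^{-18}\rceil$, with $C_0=C_0(\Sigma)$ large. Taking $C$ large, we may assume that
\begin{equation}\label{Nbig}
FL^2/\sqrt N\le\eta(\zeta/L)^8.
\end{equation}
Let $\phi\colon[L]\to[N]$ be a uniformly random injection, and split the remaining coordinates uniformly at random into two sets $I_1,I_2$. Outside an event of probability $O(1/N)$, both have size at least $N/4$. For $g\in\mathcal G$ and $u\in\Sigma^L$, let $M_u$ be the matrix, with rows indexed by $\Sigma^{I_1}$ and columns by $\Sigma^{I_2}$, obtained by restricting $g$ to $\{x:x\circ\phi=u\}$.

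\emph{Step 1: approximate identities.} Call a quadruple $(u,u',v,v')$ of words \emph{parallel} if, for some $i\in[L]$, we have $u_i=v_i$ and $u'_i=v'_i$, while $u'=u$ and $v'=v$ away from position $i$. Let $\theta$ be the largest of the quantities
\begin{equation}\label{theta}
\|M_u^*M_u-M_v^*M_v\|_2^2,\qquad\|M_uM_u^*-M_vM_v^*\|_2^2,\qquad\|M_uM_{u'}^*-M_vM_{v'}^*\|_2^2.
\end{equation}
Here $g$ ranges over $\mathcal G$, the words $u,v$ are arbitrary in the first two expressions, and $(u,u',v,v')$ is parallel in the third. We claim that $\E\theta\ll FL^2/\sqrt N$.

For the third expression, fix $g$, $i$ and the letters $c=u_i$, $c'=u'_i$, and condition on $I_1$ and $\phi(i)$. The rest of $\phi$ is then a uniformly random injection into $J'\coloneqq[N]\setminus(I_1\cup\{\phi(i)\})$. For $z,z'\in\Sigma^{I_1}$, consider the function $w\mapsto g(z,c,w)g(z',c',w)$ on $\Sigma^{J'}$. The $(z,z')$ entry of $M_uM_{u'}^*$ is the mean of this function when the other letters of $u$ are planted. Apply Lemma \ref{plant}(ii) to each entry, average in $z,z'$, and sum over the $O(FL)$ choices of $g,i,c,c'$. The first two expressions are treated in the same way, conditioning only on $I_2$ and only on $I_1$ respectively. This proves the claim.

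By \eqref{Nbig} and Markov's inequality, outside an event of probability $O(\eta)$ we have
\begin{equation}\label{good}
\theta\le(\zeta/L)^8.
\end{equation}
We assume \eqref{good} in the next two steps.

\emph{Step 2: a pseudometric.} Define $D_g(u,v)\coloneqq\|M_u-M_v\|_4$. Fix a letter $o\in\Sigma$, let $M_o$ be the matrix of the constant word $o\dots o$, and put $\tau\coloneqq\|M_o\|_4^4$. For any $u,v$, both
$$\|M_u^*M_v\|_2^2=\langle M_uM_u^*,M_vM_v^*\rangle\quad\text{and}\quad\|M_uM_v^*\|_2^2=\langle M_u^*M_u,M_v^*M_v\rangle$$
equal $\tau+O(\theta^{1/2})$. For a parallel quadruple we also have
$$\langle M_u^*M_v,M_{u'}^*M_{v'}\rangle=\langle M_uM_{u'}^*,M_vM_{v'}^*\rangle=\|M_uM_{u'}^*\|_2^2+O(\theta^{1/2})=\tau+O(\theta^{1/2}).$$
Thus $\|M_u^*M_v-M_{u'}^*M_{v'}\|_2\ll\theta^{1/4}$. Expanding $D_g(u,v)^2=\|(M_u-M_v)^*(M_u-M_v)\|_2$, we obtain $D_g(u,v)^2=D_g(u',v')^2+O(\zeta^2/L^2)$. Applying this at most $L$ times, we conclude:
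\begin{itemize}
\item[(a)] If $u,v$ agree on some set of positions, and both are altered there in the same way, then $D_g(u,v)$ changes by $O(\zeta)$.
\end{itemize}

Next, let $P,P'$ be the spectral projections of $M_oM_o^*$ and $M_o^*M_o$ onto the eigenvalues that are at least $\zeta^4$. These operators have trace at most $1$, so $P,P'$ have rank at most $\zeta^{-4}$, and
$$\|(1-P)M_u\|_4^2=\|(1-P)M_uM_u^*(1-P)\|_2\le\zeta^2+\theta^{1/2}.$$
The same bound holds for $M_u(1-P')$, whence $\|M_u-PM_uP'\|_4\ll\zeta$. The matrices $PM_uP'$ lie in the unit ball of a Euclidean space of dimension at most $\zeta^{-8}$. Covering this ball by balls of radius $\zeta$, for each $g$, we obtain:
\begin{itemize}
\item[(b)] $\Sigma^L$ can be coloured with $\exp(O(F\zeta^{-9}))$ colours so that $D_g(u,v)\ll\zeta$ for all $g\in\mathcal G$ whenever $u,v$ have the same colour.
\end{itemize}

\emph{Step 3: a sunflower.} Write $\Gamma=\{\gamma_1,\dots,\gamma_r\}$. For $B\subset[L]$ and $y\in\Sigma$, let $[B,y]$ be the word equal to $y$ on $B$ and to $o$ elsewhere. Colour $B$ by the tuple of colours of the words $[B,y]$, $y\in\Sigma$. This uses fewer than $2^b$ colours, for some integer $1\le b\ll F\zeta^{-9}$. For $C_0$ large we have $L\ge2rb^2$, and so $\binom Lb\ge2^br^bb!$. Hence more than $r^bb!$ sets of size $b$ share a colour. By the sunflower lemma \cite{er}, any such family contains sets $B\cup B_0,\dots,B\cup B_r$ in which $B,B_0,\dots,B_r$ are disjoint and the petals $B_0,\dots,B_r$ are non-empty.

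For $i\ne j$, the words $[B\cup B_i,y]$ and $[B\cup B_j,y]$ have the same colour and agree outside $B_i\cup B_j$. By (a) and (b), if any word equals $y$ on $B_i$ and $o$ on $B_j$, then exchanging these two values moves it by $O(\zeta)$ in each $D_g$.

Let $\ell_0(y)$ be the word equal to $\gamma_iy$ on $B_i$ for $1\le i\le r$, and to $o$ elsewhere. Then $\ell_0$ is a line. Since $\Gamma$ is transitive, the lists $(\gamma_iy)_i$ and $(\gamma_iy')_i$ are rearrangements of each other for any $y,y'$. Each transposition of the list can be carried out by three of the above exchanges, using $B_0$ as a spare petal. Therefore
\begin{equation}\label{ell0}
D_g(\ell_0(y),\ell_0(y'))\ll\zeta\qquad(g\in\mathcal G,\ y,y'\in\Sigma).
\end{equation}

\emph{Step 4: conclusion.} If \eqref{good} fails, let $\ell_0$ be any line in $\Sigma^L$. In either case, form $\ell$ by writing $\ell_0$ on the image of $\phi$ and filling $I_1\cup I_2$ uniformly at random. Put $J\coloneqq[N]\setminus I_2$. By Lemma \ref{plant}(i) with a two-letter alphabet, $J$ is within $O(L/\sqrt N)$ of a uniformly random set. Given $J$, the map $\phi$ is a uniformly random injection into $J$. A second application of that lemma shows that, for each $y$, the pair $(J,\ell(y))$ is within $O(L/\sqrt N)$ of uniform. This is at most $\eta$ by \eqref{Nbig}, as $C_0$ is large. In particular $\ell$ is $\eta$-uniform.

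Fix $g,y,y'$. Let $g'$ be the minimiser in the definition of $e_K(g)$ for the set $J$. Put $Y\coloneqq M_{\ell_0(y)}-M_{\ell_0(y')}$, and define $Y'$ similarly from $g'$. By the previous paragraph, $\E\|Y-Y'\|_2^2\ll e_K(g)+\eta$. As $Y'$ has rank at most $2K$,
$$\|Y\|_2^2=\langle Y,Y'\rangle+\langle Y,Y-Y'\rangle\le2\sqrt{2K}\,\|Y\|_4+\|Y\|_2\|Y-Y'\|_2.$$
When \eqref{good} holds, \eqref{ell0} now gives $\|Y\|_2^2\ll\eta+\|Y-Y'\|_2^2$. Taking expectations completes the proof.
\end{proof}

\section{A finitary correspondence principle}\label{corr-sec}

In this section and the next, $d,m,n,f$ are as in Theorem \ref{lower}. We set
$$s\coloneqq d-1,\qquad R\coloneqq m^{2^{s+6}},\qquad\kappa\coloneqq m/R,\qquad N\coloneqq R^{C_1},$$
where $C_1=C_1(d,\Sigma)$ is a large integer. We may assume that $n\ge(mNR)^2$.

We build a random model of $f$ as follows. Choose a uniformly random injection $\phi\colon[m]\times[N]\to[n]$. Distribute the other coordinates independently and uniformly among sets $I_0,\dots,I_d$, and fix the coordinates in $I_0$ uniformly at random. For $1\le j\le s$, let $Z_j$ be a list of $R$ independent uniform samples from $\Sigma^{I_j}$, regarded as a probability space with $R$ points. Let $Z_d\coloneqq\Sigma^{I_d}$. For $t\in[m]$, let $V_t$ be a copy of $\Sigma^N$ occupying the coordinates $\phi(\{t\}\times[N])$. Then $f$ induces a function, still denoted by $f$, on
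\begin{equation}\label{model}
V_1\times\dots\times V_m\times Z_1\times\dots\times Z_d.
\end{equation}

\begin{definition}[Refining the model]\
\begin{itemize}
\item[(i)] A \emph{refinement procedure} replaces $V_1,\dots,V_m$, in this order, by the images of random lines in $\Sigma^N$. Each line may depend in any way on all previous random choices, but must be $1/R$-uniform conditionally on them. We speak of \emph{time $t$} when $t$ replacements have been made.
\item[(ii)] The \emph{variables} at time $t$ are one variable ranging over each of $V_1,\dots,V_t$, together with the individual coordinates of $V_{t+1},\dots,V_m$. A \emph{labelling} at time $t$ is a deterministic map $\sigma$ from the variables to $\{0,\dots,d\}$. Variables with label $0$ are \emph{frozen}.
\item[(iii)] Given $\sigma$ and $j\in[d]$, let $X_j$ be the product of $Z_j$ with the ranges of the variables labelled $j$. For each value of the frozen variables, $f$ is a function on $X_1\times\dots\times X_d$. We let $\mathcal E(\sigma)$ be the mean of $\Box(f)$ over the frozen variables.
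\item[(iv)] Given $j\in[d]$, the frozen variables, and two points of $X_i$ for each $i\ne j$, multiply the values of $f$ over the $2^{d-1}$ ways of selecting one point from each pair, and average the result over $X_j$. This defines a $1$-bounded function $\Lambda_{\sigma,j}$ of the given data. Its mean square is $\mathcal E(\sigma)$.
\end{itemize}
\end{definition}

For a function or matrix $\Psi$ attached to the model, we write $\|\Psi\|_*$ for its root mean square over all of its arguments and all random choices.

\begin{proposition}[Correspondence principle]\label{corr}
The following hold for every refinement procedure, at every time, and for every labelling $\sigma$.
\begin{itemize}
\item[(i)] (Box averages agree) $\E\,\mathcal E(\sigma)=\Box^d(f)+O(\kappa)$.
\item[(ii)] (Frozen variables are irrelevant) If $j\in[d]$, and $\E_T$ denotes the average over a deterministic set $T$ of frozen variables, then $\|\Lambda_{\sigma,j}-\E_T\Lambda_{\sigma,j}\|_*^2\ll\kappa$.
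\item[(iii)] (Uniformity) A uniformly random point of \eqref{model}, viewed in $\Sigma^n$, has law within $\kappa$ of uniform.
\end{itemize}
\end{proposition}

\begin{proof}
We first prove (i) at time $0$. The labelling $\sigma$ and the sets $I_0,\dots,I_d$ together define a labelling $\hat\sigma$ of $[n]$. By Lemma \ref{plant}(i), $\hat\sigma$ is within $O(mN/\sqrt n)=O(1/R)$ of uniform. Two independent draws from $Z_j$, $j\le s$, use different entries of the list with probability $1-1/R$, and in that case they are independent uniform elements of $\Sigma^{I_j}$. Hence
$$\E\,\mathcal E(\sigma)=\E\,\Box_{\hat\sigma}(f)+O(1/R)=\Box^d(f)+O(1/R).$$

A labelling at a later time induces one at all earlier times. Consider the replacement of some $V_t$ that has taken place, conditionally on the previous choices. The uniform measures on the possible lines average to a measure within $1/R$ of the uniform measure on $\Sigma^N$. If $V_t$ is frozen, then $\mathcal E(\sigma)$ is linear in the measure on $V_t$, so its expectation changes by $O(1/R)$. Otherwise, by Lemma \ref{box}(i), its expectation decreases by at most $O(1/R)$. Writing $0$ for the labelling that freezes everything, we conclude that
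$$\E\,\mathcal E(\sigma)\ge\Box^d(f)-O(\kappa),\qquad\E\,\mathcal E(0)=\Box^d(f)+O(\kappa).$$

Now let $T$ be a set of frozen variables, and let $\sigma'$ be obtained from $\sigma$ by giving them the label $j$. Then $\Lambda_{\sigma',j}=\E_T\Lambda_{\sigma,j}$. By Pythagoras' theorem, in every realisation of the model,
\begin{equation}\label{pyth}
\mathcal E(\sigma)-\mathcal E(\sigma')\ \text{ is the mean square of }\ \Lambda_{\sigma,j}-\E_T\Lambda_{\sigma,j}.
\end{equation}
In particular $\mathcal E(\sigma')\le\mathcal E(\sigma)$. Iterating this gives $\mathcal E(\sigma)\le\mathcal E(0)$ for every $\sigma$, which completes the proof of (i). Claim (ii) follows from (i) and \eqref{pyth}. Finally, the point in (iii) is exactly uniform at time $0$, and each replacement changes its law by at most $1/R$.
\end{proof}

\section{Proof of degree lowering}\label{lower-sec}

A map $\sigma\colon[m]\to\{0,\dots,s\}$ defines a labelling at every time, in which all of $V_t$ receives the label $\sigma(t)$. We write $\lambda_\sigma\coloneqq\Lambda_{\sigma,d}$. Explicitly,
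\begin{equation}\label{lambda}
\lambda_\sigma(x,y,a^0,a^1)=\E_{z\in Z_d}\prod_{\omega\in\{0,1\}^s}f(x_\omega,a_\omega,z),
\end{equation}
where $x,y\in V_1\times\dots\times V_m$, $a^0,a^1\in Z_1\times\dots\times Z_s$, the point $x_\omega$ is formed from $x,y$ according to $\sigma$, and $a_\omega\coloneqq(a_1^{\omega_1},\dots,a_s^{\omega_s})$. Thus all the $\lambda_\sigma$ are defined on the same space.

Our aim is to make each $\lambda_\sigma$ close to $\lambda_0$. Call $\sigma$ \emph{simple} if it uses each non-zero label at most once. There are only polynomially many simple labellings, and we treat them first.

\begin{lemma}[Choosing the lines]\label{simple}
There is a refinement procedure such that, at time $m$, we have $\|\lambda_\sigma-\lambda_0\|_*\ll\kappa^{1/12}$ for all simple $\sigma$.
\end{lemma}

\begin{proof}
We describe how to replace $V_t$. Let $j\in[s]$, and let $\sigma$ be simple, supported in $[t-1]$, and without the label $j$. Let $\sigma^+$ be obtained from $\sigma$ by giving $t$ the label $j$. We will arrange that, at time $t$,
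\begin{equation}\label{onestep}
\|\lambda_{\sigma^+}-\lambda_\sigma\|_*\ll\kappa^{1/12}
\end{equation}
for all such pairs $(j,\sigma)$. This suffices. Indeed, $V_{t+1},\dots,V_m$ are frozen in both labellings, so the later replacements change the square of the left-hand side by $O(\kappa)$ in total. Moreover, any simple labelling is reached from $0$ by at most $s$ steps of the form $\sigma\mapsto\sigma^+$, with increasing $t$.

We work for the moment at time $t-1$. Given $(j,\sigma)$, let $T$ consist of the variables in those $V_{t'}$ with $t'\ne t$ and $\sigma(t')=0$, and relabel them with $d$. Now only $V_t=\Sigma^N$ is frozen, $X_j=Z_j$, and $|X_i|\le|\Sigma|R$ for all $i\le s$. Let $h$ denote a choice of two points in each $X_i$ with $i\in[s]\setminus\{j\}$. For $x\in V_t$, define a matrix $M_x$ with rows indexed by $Z_j$ and columns by $X_d$, by multiplying the values of $f$ over the $2^{s-1}$ ways of selecting one point from each pair in $h$. All averages below include an average over $h$.

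Choose $x^0\in\Sigma^N$ uniformly at random, and put $W\coloneqq M_{x^0}$ and $H\coloneqq W^*W$. The entries of $M_x^*M_x$ form the function $\Lambda_{\cdot,j}$ of the present labelling. So Proposition \ref{corr}(ii) gives, for uniform $x\in\Sigma^N$,
\begin{equation}\label{gram}
\|M_x^*M_x-H\|_*^2\ll\kappa.
\end{equation}
Next, let $I\subset[N]$, and for $x,y\in\Sigma^N$ write $x'\coloneqq(y_I,x_{[N]\setminus I})$ and $x''\coloneqq(x_I,y_{[N]\setminus I})$. Give the coordinates $I$ of $V_t$ the label $j$, leaving the others frozen. The entries of $M_xM_{x'}^*$ then form the function $\Lambda_{\cdot,d}$, and $M_{x''}M_y^*$ is the same function with the frozen variables resampled. By Proposition \ref{corr}(ii) again,
\begin{equation}\label{square}
\|M_xM_{x'}^*-M_{x''}M_y^*\|_*^2\ll\kappa.
\end{equation}

Consider the $1$-bounded $R\times R$ matrix $G(x)\coloneqq M_xHW^*$. Replace $H$ by $M_{x'}^*M_{x'}$ using \eqref{gram}, and then apply \eqref{square}. This gives
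$$\big\|G(x)-(M_{x''}M_y^*)(M_{x'}W^*)\big\|_*^2\ll\kappa.$$
For fixed $y$, the two bracketed factors are $1$-bounded $R\times R$ matrices, depending only on $x_I$ and only on $x_{[N]\setminus I}$ respectively. Each entry of their product thus has rank at most $R$ across $I$. Averaging in $I$, we find that for each $(j,\sigma)$,
\begin{equation}\label{lowrank}
\E\,e_R(g)\ll\kappa,
\end{equation}
where $g$ is a uniformly random entry of $G$.

Let $\mathcal G$ be the family of all entries of $G$, for all choices of $j,\sigma,h$. It has $O(m^sR^{2s})$ members. Since $C_1$ is large, we may apply Proposition \ref{lines} with $K=R$ and $\eta=1/R$, conditionally on all choices made so far (including $x^0$). We replace $V_t$ by the resulting line.

Let $x,y$ now be independent uniform points on this line, and put $Y\coloneqq M_x-M_y$ and $Q\coloneqq Y^*Y$. By Proposition \ref{lines} and \eqref{lowrank},
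$$\E\tr(QH^3)=\E\|G(x)-G(y)\|_2^2\ll\kappa.$$
Both $Q$ and $H$ are positive semidefinite, and $\tr Q\le4$. H\"older's inequality in an eigenbasis of $H$ therefore gives $\E\tr(QH)\ll\kappa^{1/3}$. Since $Q\preceq2M_x^*M_x+2M_y^*M_y$, we have
$$\|Y\|_4^4=\tr Q^2\le4\tr(QH)+O\big(\|M_x^*M_x-H\|_2+\|M_y^*M_y-H\|_2\big).$$
The line is conditionally $1/R$-uniform, so \eqref{gram} remains valid for $x$ and for $y$. Hence $\E\|Y\|_4^4\ll\kappa^{1/3}$, and thus
$$\|M_xM_y^*-M_xM_x^*\|_*\ll\kappa^{1/12}.$$
But $M_xM_y^*=\E_T\lambda_{\sigma^+}$ and $M_xM_x^*=\E_T\lambda_\sigma$. Proposition \ref{corr}(ii), applied at time $t$, now yields \eqref{onestep}.
\end{proof}

From now on we use this refinement procedure and work at time $m$. The remaining labellings are handled by the triangle inequality, one label at a time.

\begin{lemma}[From simple labellings to all labellings]\label{all}
For every $\sigma\colon[m]\to\{0,\dots,s\}$ we have $\|\lambda_\sigma-\lambda_0\|_*\ll1/m$.
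\end{lemma}

\begin{proof}
For $0\le j\le s$, let $\eps_j$ be the maximum of $\|\lambda_\sigma-\lambda_0\|_*$ over those $\sigma$ that use each label greater than $j$ at most once. By Lemma \ref{simple}, $\eps_0\ll\kappa^{1/12}\le m^{-3\cdot2^s}$. It is enough to show that $\eps_j\ll m\eps_{j-1}^{1/2}$, for then $\eps_s\ll m^2\eps_0^{2^{-s}}\ll1/m$.

Let $\sigma$ be as in the definition of $\eps_j$, and put $S\coloneqq\sigma^{-1}(j)$. Let $\sigma'$ be obtained from $\sigma$ by freezing $S$, and for $t\in S$ let $\sigma_t$ be obtained by freezing $S\setminus\{t\}$. Both occur in the definition of $\eps_{j-1}$.

Fix all the arguments in \eqref{lambda} other than $a_j^0,a_j^1$ and the components of $x,y$ in $S$. For $u\in\prod_{t\in S}V_t$, let $M_u$ be the matrix whose $(a_j^0,z)$ entry is the product of the factors in \eqref{lambda} with $\omega_j=0$, evaluated with $x_S=u$. Then $\lambda_\sigma=M_{x_S}M_{y_S}^*$ and $\lambda_{\sigma'}=M_{x_S}M_{x_S}^*$.

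Let $u$ be uniform, and let $u'$ be obtained by resampling its component $t$. Then
$$\|M_u(M_u-M_{u'})^*\|_*=\|\lambda_{\sigma'}-\lambda_{\sigma_t}\|_*\le2\eps_{j-1}.$$
The same holds with $u,u'$ interchanged. Adding the two bounds gives
$$\big(\E\|M_u-M_{u'}\|_4^4\big)^{1/2}=\|(M_u-M_{u'})(M_u-M_{u'})^*\|_*\le4\eps_{j-1}.$$
We can pass from $x_S$ to $y_S$ by at most $m$ such resamplings. By Minkowski's inequality,
$$\|\lambda_\sigma-\lambda_{\sigma'}\|_*\le\big(\E\|M_{x_S}-M_{y_S}\|_4^4\big)^{1/4}\le2m\eps_{j-1}^{1/2}.$$
As $\|\lambda_{\sigma'}-\lambda_0\|_*\le\eps_{j-1}\le2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Form $\iota$ from the lines $V_1,\dots,V_m$, the values fixed on $I_0$, and a uniformly random point of $Z_1\times\dots\times Z_d$. It is $\kappa$-uniform by Proposition \ref{corr}(iii).

Let $\bar\lambda\coloneqq\E_x\lambda_0$, a function of $a^0,a^1$. By Proposition \ref{corr}(i), with every variable labelled $d$,
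$$\E|\bar\lambda|\ge\E\,\bar\lambda^2=\Box^d(f)+O(\kappa).$$
Let $\sigma\colon[m]\to\{0,\dots,s\}$. By Proposition \ref{corr}(ii) and Lemma \ref{all}, $\|\lambda_\sigma-\bar\lambda\|_*\ll1/m$. Therefore
$$\E\,|\E_{x,y}\lambda_\sigma|\ge\Box^d(f)-O(1/m).$$
On the other hand, applying Lemma \ref{box}(ii) to \eqref{lambda}, for each value of $z$ and of the frozen variables, gives
$$|\E_{x,y}\lambda_\sigma|\le2^{-s}\sum_{\omega\in\{0,1\}^s}\E_{z\in Z_d}\Box_\sigma\big(f(\cdot,a_\omega,z)\big).$$
Each $(a_\omega,z)$ is uniform in $Z_1\times\dots\times Z_d$, so the right-hand side has expectation $\E\,\Box_\sigma(f\circ\iota)$. Averaging in $\sigma$ gives the theorem.
\end{proof}

\section{Concluding the proof of the density theorem}\label{conclude-sec}

\subsection{Patterns with a transitive symmetry}

Suppose first that the pairwise connected pattern $\Pat$ is invariant under the diagonal action of a transitive group $\Gamma$. This already covers Example \ref{ex}. Since $\Pat$ contains the constant tuples, subspaces map $\Pat$-configurations to $\Pat$-configurations.

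\begin{proposition}[Density increment]\label{incr}
There are constants $C\ge2$ and $0<c<1$, depending only on $\Pat$, with the following property. Let $A\subset\Sigma^n$ have density $\delta>0$ and contain no $\Pat$-configuration, and put $\eps\coloneqq(\delta^k/2k)^{2^{k-1}}$. If $n\ge C\eps^{-C}$, then there is a subspace $\iota$ of dimension at least $n^c$ such that $\iota^{-1}(A)$ has density at least $\delta+\eps/8$.
\end{proposition}

\begin{proof}
Let $x^1,\dots,x^k\in\Sigma^n$ have independent columns drawn uniformly from $\Pat$. For $i\ne j$, connectivity provides an element of $\Pat$ whose entries $i,j$ differ. The points therefore fail to be distinct with probability at most $k^2(1-1/|\Pat|)^n\le\delta^k/2$. Hence $\E\prod_i1_A(x^i)\le\delta^k/2$.

Put $f\coloneqq1_A-\delta$. By telescoping, there are $1$-bounded functions $f_1,\dots,f_k$, one of which is $f$, with $|\E\prod_if_i(x^i)|\ge\delta^k/2k$. Lemma \ref{gvn} then gives $\E\,\Box^{k-1}(f\circ\iota_0)\ge\eps$, where $\iota_0$ is a random subcube of density $\beta\gg1$.

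We now apply Theorem \ref{lower} $k-2$ times, each time conditionally on the subspace obtained so far. We then pass to a random subcube $\iota'$ of density $1/2$, noting that $\Box^1(g)=\E(\E_yg(\iota'(y)))^2$ for any $g$. A random subcube of fixed density in $\Sigma^{n'}$ has less than half its expected dimension with probability $O(1/n')$. When this happens to $\iota_0$ or $\iota'$ we use the identity map instead, at a cost of $O(1/n')$ in our estimates. Errors of uniformity add under composition. So for some $c>0$ we obtain an $O(n^{-c})$-uniform random subspace $\iota$, of dimension at least $n^c$, such that $\Delta\coloneqq\E_yf(\iota(y))$ obeys
$$\E\Delta=O(n^{-c}),\qquad\E|\Delta|\ge\E\Delta^2\ge\eps-O(n^{-c}).$$
For $C$ large, it follows that $\Delta\ge\eps/8$ with positive probability.
\end{proof}

The proposition can be applied at most $8/\eps$ times in succession, where $\eps$ is computed from the initial density. Thus $n^{c^J}<C\eps^{-C}$ for some $J\le8/\eps$. Taking logarithms twice gives
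$$\log\log n\ll1/\eps\ll\delta^{-k2^{k-1}}.$$
This proves Theorem \ref{main-pat} for such patterns, and with it Theorem \ref{main-ap}.

\subsection{Balanced patterns}

A balanced pattern acquires a transitive symmetry after a change of alphabet.

\begin{lemma}[Symmetrising a pattern]\label{symm}
Let $\Pat\subset\Sigma^k$ be a balanced, pairwise connected pattern. Then there are $q\ge1$ and an orbit $\Sigma'\subset\Sigma^q$ of the symmetric group $S_q$, with $|\Sigma'|\ge2$, such that the set $\Pat'$ of tuples in $(\Sigma')^k$ with all columns in $\Pat$ is a pairwise connected, $S_q$-invariant pattern.
\end{lemma}

\begin{proof}
Equality of marginals is a system of rational linear equations, so there is a rational distribution with support $\Pat$ and equal marginals. Clearing denominators, we obtain words $w^1,\dots,w^k\in\Sigma^q$ that are rearrangements of one another, and whose set of columns is exactly $\Pat$. Let $\Sigma'$ be their common orbit. Every letter occurs in $w^1$, so $|\Sigma'|\ge2$. Clearly $\Pat'$ is an invariant pattern.

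Fix $i\ne j$. As $\Pat'$ contains the constant tuples, it suffices to show that the graph on $\Sigma'$ with edges $\{v^i,v^j\}$, $v\in\Pat'$, is connected. The group $S_q$ permutes the components of this graph. Let $\mathcal C$ be the component containing $w^i$ and $w^j$. Its stabiliser contains every transposition that fixes $w^i$ or $w^j$, that is, every transposition of two positions whose columns agree in entry $i$ or in entry $j$. Since $\Pat$ is pairwise connected, these transpositions form a connected graph on $[q]$, and so they generate $S_q$. Hence $\mathcal C=\Sigma'$.
\end{proof}

Now let $\Pat$ and $A$ be as in Theorem \ref{main-pat}, with $A$ of density $\delta$. We may assume that $n$ is large. Put $m\coloneqq\lfloor n^{1/4}\rfloor$. Embed $(\Sigma')^m\subset\Sigma^{qm}$ into $\Sigma^n$ by means of a uniformly random injection $[qm]\to[n]$, filling the other coordinates uniformly at random. By Lemma \ref{plant}(i), the preimage of $A$ has expected density $\delta+O(n^{-1/4})$. It contains no $\Pat'$-configuration, since the image of one would be a $\Pat$-configuration in $A$. The case already proved gives
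$$\delta\ll_{\Pat}(\log\log m)^{-c_k}+n^{-1/4},$$
and Theorem \ref{main-pat} follows.

\appendix

\section{A review of box averages}\label{box-app}

We record here the standard estimates used above.

\begin{lemma}[Basic properties]\label{box}
Let $\Phi$ and $\Phi_\omega$, $\omega\in\{0,1\}^d$, be $1$-bounded functions on a product $X_1\times\dots\times X_d$ of finite probability spaces.
\begin{itemize}
\item[(i)] As a function of the measure on $X_j$, the quantity $\Box(\Phi)$ is convex, and is $O(1)$-Lipschitz in total variation.
\item[(ii)] We have $|\E_{x^0,x^1}\prod_\omega\Phi_\omega(x_1^{\omega_1},\dots,x_d^{\omega_d})|\le2^{-d}\sum_\omega\Box(\Phi_\omega)$.
\item[(iii)] If $b_1,\dots,b_d$ are $1$-bounded and $b_j$ does not depend on the $j$-th variable, then $|\E\,\Phi b_1\cdots b_d|^{2^d}\le\Box(\Phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), note that $\Box(\Phi)$ is an average of squares of integrals of $1$-bounded functions over $X_j$. Claim (ii) is the Gowers--Cauchy--Schwarz inequality followed by the inequality of arithmetic and geometric means, and (iii) is $d$ applications of the Cauchy--Schwarz inequality. See \cite[Appendix B]{gt} for both.
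\end{proof}

\begin{lemma}[Generalised von Neumann inequality]\label{gvn}
Let $\Pat\subset\Sigma^k$ be pairwise connected and invariant under a transitive group, and put $d\coloneqq k-1$. There is $0<\beta\le1$, depending only on $\Pat$, with the following property. If $x^1,\dots,x^k\in\Sigma^n$ have independent uniform columns in $\Pat$, and $f_1,\dots,f_k$ are $1$-bounded, then for each $i\in[k]$,
$$\Big|\E\prod_{j=1}^kf_j(x^j)\Big|^{2^d}\le\E\,\Box^d(f_i\circ\iota),$$
where $\iota$ is a random subcube of density $\beta$.
\end{lemma}

\begin{proof}
We may take $i=k$. By transitivity, each entry of a uniform element of $\Pat$ is uniform in $\Sigma$. Fix a partition $[n]=A_1\cup\dots\cup A_d$, and condition on the restrictions $x^j|_{A_j}$ for $j\in[d]$. The $d$ blocks of columns remain independent, and $f_j(x^j)$ no longer depends on the $j$-th block. By Lemma \ref{box}(iii) and Jensen's inequality, the left-hand side is at most
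\begin{equation}\label{noisy}
\E\prod_{\omega\in\{0,1\}^d}f_k(x_\omega).
\end{equation}
Here $x_\omega$ is formed from $x,y$ by giving $A_j$ the label $j$. The pairs $(x_l,y_l)$ are independent, and for $l\in A_j$ such a pair consists of two conditionally independent copies of the $k$-th entry of a column, given its $j$-th entry.

The Markov operator $\mathsf T_j$ of this pair is positive semidefinite. By pairwise connectivity its eigenvalue $1$ is simple. Hence
$$0\preceq\mathsf T_j\preceq\mathsf T\coloneqq(1-\beta_0)\,\mathrm{Id}+\beta_0\Pi$$
for some $0<\beta_0\le1/2$ depending only on $\Pat$, where $\Pi$ is the projection onto the constants. These inequalities pass to tensor powers. When the pairs outside $A_j$ are fixed, \eqref{noisy} has the form $\langle G,\mathsf T_j^{\otimes A_j}G\rangle$. So it does not decrease if we replace $\mathsf T_1,\dots,\mathsf T_d$ by $\mathsf T$, one at a time.

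The operator $\mathsf T$ resamples a coordinate with probability $\beta_0$ and freezes it otherwise. Averaging over a uniformly random partition, we obtain the bound $\E\,\Box_\sigma(f_k)$, in which the coordinates are labelled independently and each non-zero label has probability $\beta_0/d$. This is the claim, with $\beta\coloneqq(d+1)\beta_0/d$.
\end{proof}

\end{document}
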